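# Irreducibility, hypertranscendence and algebraic independence of the discrete Painlevé transcendents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We treat every discrete Painlevé equation in Sakai's classification (additive, multiplicative or elliptic, with non-torsion step) at every value of its parameters. A solution that is neither algebraic nor of Riccati type satisfies no algebraic differential equation. Nor can it be obtained by successively solving linear difference equations, first-order difference equations and algebraic differential equations. Every algebraic relation among such solutions and their derivatives comes from an isomorphism between canonical finite covers of the spaces of initial conditions. The Malgrange groupoid is always the full area-preserving groupoid.

## 1. Introduction

Biane [Bi] solved an inverse scattering problem for $q$-Gamma weights by showing that the Verblunsky coefficients satisfy a discrete Painlevé equation in the sense of Sakai [Sa]. Many problems on orthogonal polynomials and random matrices have answers of this form. Is such an answer final, or can the solution be expressed through simpler functions?

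For the differential Painlevé equations this is Painlevé's irreducibility problem, solved by K. Nishioka, Umemura and their school. Nagloo and Pillay [NP] later proved algebraic independence of solutions for generic parameters. For the discrete equations, the best previous results I know are these.

* S. Nishioka [Ni] proved irreducibility for particular equations, of surface types $A_7^{(1)}$, $A_7^{(1)\prime}$, $A_6^{(1)}$ and $D_7^{(1)}$, by computations specific to each.
* Casale and Davy [CD] computed the Malgrange groupoid for *very general* parameters, using a continuous limit to a differential Painlevé equation. They left the deduction of irreducibility to future work.
* General versions of Hölder's theorem on the differential transcendence of $\Gamma$ are known for *linear* difference equations [HS, ADH].

We solve the irreducibility problem for all the equations and all parameters. We also prove a nonlinear Hölder theorem and determine all relations between transcendents.

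### Setting

Fields have characteristic zero. A *$\sigma$-field* is a field with an automorphism $\sigma$. A *$(\sigma,\partial)$-field* also has a derivation $\partial$ commuting with $\sigma$.

A *Sakai surface* over an algebraically closed field $k$ is a smooth projective rational surface $X$ such that
$$\delta=-K_X\ \text{is nef},\qquad \delta^2=0,\qquad h^0(m\delta)=1\quad(m\ge1).$$
These are the generalized Halphen surfaces with no elliptic fibration. Let $D$ be the unique anticanonical divisor and $\omega$ a rational 2-form with divisor $-D$. In Sakai's families the last condition says that the step $\mathcal O_D(D)$ is not torsion; for $q$-difference equations, that $q$ is not a root of unity.

If $k$ is a $\sigma$-field, a *discrete Painlevé equation* over $k$ is a Sakai surface $X$ with a scheme automorphism $\Phi$ that induces $\sigma$ on $k$ and has infinite order on $\operatorname{Pic}X$. We also write $\sigma$ for the action of $\Phi$ on $k(X)$. In rational coordinates the equation reads $\sigma(y)=\varphi(y)$, where $\varphi:X\to X^\sigma$ is an isomorphism. The definition covers every translation direction and every projective reduction. It is stable under taking powers of $\Phi$ and under extension of $k$.

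For the theorems, let $T$ be $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve over $\mathbb C$. Let $\sigma$ be a non-torsion translation of $T$ and $\partial\neq 0$ an invariant derivation. Fix an algebraically closed $(\sigma,\partial)$-field $\mathcal U\supset\mathbb C(T)$, for example the algebraic closure of a field of meromorphic functions. Let $k$ be the algebraic closure of $\mathbb C(T)$ in $\mathcal U$. We call this the *standard base*.

A *solution* is a point $y\in(X\setminus D)(\mathcal U)$ with $\sigma(y)=\varphi(y)$. There are three kinds:

* $y$ is *algebraic* if $y\in X(k)$;
* $y$ is *of Riccati type* if it lies on a *nodal curve*, that is, a smooth rational $(-2)$-curve disjoint from $D$ (a power of $\varphi$ acts on such a curve by a Möbius transformation);
* $y$ is a *transcendent* otherwise.

We call $y$ *generic over $L$* if $\operatorname{trdeg}_LL(y)=2$. In that case we write $y=(f,g)$, using any two generators of $k(X)$.

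### Results

Let $(X,\Phi)$ be any discrete Painlevé equation over the standard base.

**Theorem A (minimality).** *Let $y$ be a solution not of Riccati type, and $L\supset k$ a $\sigma$-subfield of $\mathcal U$. Then $y$ is algebraic or generic over $L$. In particular, transcendents are generic over $k$. Only countably many algebraic solutions are not of Riccati type.*

**Theorem B (hypertranscendence).** *If a solution $y=(f,g)$ is generic over a $(\sigma,\partial)$-subfield $L\supset k$, then $f,g,\partial f,\partial g,\partial^2f,\partial^2g,\dots$ are algebraically independent over $L$.*

**Theorem C (irreducibility).** *Let $k=L_0\subset\dots\subset L_n\subset\mathcal U$, where $L_{i+1}$ is the algebraically closed $(\sigma,\partial)$-field generated over $L_i$ by a solution $z$ of one of the following:*

1. *an algebraic differential equation over $L_i$, of any order;*
2. *a first-order equation $P(z,\sigma z)=0$, with $0\ne P\in L_i[u,v]$;*
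3. *an equation $\sigma z=a\cdot z$ with $a\in G(L_i)$, where $G$ is a connected algebraic group acting on a variety, all defined over $L_i^\sigma$. This includes all invertible linear and affine difference systems.*

*Then every transcendent is generic over $L_n$, and so satisfies no algebraic differential equation over $L_n$.*

Such towers can contain all $\sigma$-periodic functions, the Gamma and hypergeometric functions attached to $\sigma$, and the differential Painlevé transcendents. The proof of genericity also applies to towers of $\sigma$-fields without a derivation, built from steps 2 and 3. This gives irreducibility in the sense of [CD].

Let $X^\circ$ be the complement of $D$ and the nodal curves.

**Theorem D (relations).** *The étale fundamental group of $X^\circ$ is finite. Its universal cover is an open subset of a Sakai surface $\widetilde X$, which carries a lift of $\Phi$ and has finite automorphism group.*

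*Let $y_1,\dots,y_n$ be solutions of discrete Painlevé equations $X_1,\dots,X_n$, each generic over a $(\sigma,\partial)$-subfield $L\supset k$. Their $2n$ coordinates and all derivatives of these are algebraically independent over $L$, unless for some $i\ne j$ a $k$-isomorphism $\widetilde X_i\to\widetilde X_j$ sends a lift of $y_i$ to a lift of $y_j$.*

So all relations come from Bäcklund transformations and from the quotient maps known as folding transformations [TOS, BS].

**Theorem E (Galois groupoid).** *Suppose $\sigma\omega=\omega$, as in Sakai's families. For every $j$, the only $\Phi$-invariant rational functions on the bundle of $j$-jets of area-preserving frames of $X$ are the complex constants. That is, the fibred Malgrange groupoid of [CD] consists of all area-preserving maps between fibres.*

As an explicit case, take the Jimbo–Sakai $q$-Painlevé VI equation [JS], which lives on the same $A_3^{(1)}$ surfaces as Biane's equation. With $\bar f(t)=f(qt)$ and $q$ not a root of unity, it is
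$$\frac{g\bar g}{b_3b_4}=\frac{(f-ta_1)(f-ta_2)}{(f-a_3)(f-a_4)},\qquad \frac{f\bar f}{a_3a_4}=\frac{(\bar g-tb_1)(\bar g-tb_2)}{(\bar g-b_3)(\bar g-b_4)},\qquad \frac{b_1b_2}{b_3b_4}=q\frac{a_1a_2}{a_3a_4}.$$

**Corollary F.** *Suppose that $q,\ a_1/a_2,\ a_3/a_4,\ b_1/b_2,\ b_3/b_4$ are multiplicatively independent. Let $(f_i,g_i)$ be distinct non-rational solutions, with $f_i,g_i$ nonzero meromorphic functions on $\mathbb C^*$. Then the $f_i$, the $g_i$ and all their derivatives are algebraically independent over $\mathbb C(t)$.*

We do not classify the algebraic solutions.

**Method.** The proofs do not distinguish between surface types. Excluding invariant foliations and affine structures is the strategy of Cantat and Loray [CL] for Painlevé VI. Lemma 3 is a form of Sakai's period criterion. Proposition 6 uses arguments in the style of Gizatullin [Gi] and Mase [Ma]. Equation (4) is the integrability condition of [HS].

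In §§2–4, $k$ is any algebraically closed $\sigma$-field, except in Lemma 5(b). A statement about finitely many varieties and maps may be checked over $\mathbb C$, by descending to a countable algebraically closed field and embedding it. We do this without further comment.

## 2. Sakai surfaces

The lattice $\operatorname{Pic}X$ has signature $(1,9)$. The class $\delta$ is primitive because $X$ contains a $(-1)$-curve, and $\delta^\perp/\mathbb Z\delta$ is negative definite. Call an irreducible curve $C$ *null* if $\delta\cdot C=0$. Let $R\subset\operatorname{Pic}X\otimes\mathbb Q$ be the span of the null curves.

**Lemma 1.** *The classes of the null curves are linearly independent. The null curves are the components of $D$, which is connected, and the nodal curves, which form ADE configurations. Moreover $\mathcal O(X^\circ)=k$ and, over $\mathbb C$, $H^1(X^\circ,\mathbb C)=0$.*

*Proof.* A linear relation gives linearly equivalent nonzero effective divisors $P,P'$, supported on null curves, with no common component. Then $P^2=P\cdot P'\ge0$, so $P\sim m\delta$ for some $m\geq1$. Hence $P=P'=mD$, which is absurd.

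The components of $D$ are null because $\delta$ is nef. A connected component of $D$ has square zero, so it equals $mD$; thus $D$ is connected. The other null curves are disjoint from $D$. Their span does not contain $\delta$, so it is negative definite. By adjunction they are nodal curves.

If a rational function has only null poles, it has only null zeros, so it is constant by independence. Finally, the Gysin sequence identifies $H^1(X^\circ)$ with the space of linear relations among the null curves. ∎

In particular, extending $k$ creates no new null curves, since a nodal curve is the only effective divisor in its class.

**Lemma 2.** *Let $A$ be an isometry of $\operatorname{Pic}X$ that fixes $\delta$ and permutes the classes of the null curves.*

(a) *If $A$ is the identity on $\delta^\perp$, then $A=1$.*

(b) *If $A$ has infinite order, every $A$-periodic class lies in $\delta^\perp$. Also $A^j\beta=\beta+n\delta$ for some $\beta\in R^\perp$, $j\ge1$ and $n\ne0$.*

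*Proof.* (a) The class $Ax-x$ is orthogonal to $\delta^\perp$, so it equals $c\delta$. If $x\cdot\delta\neq0$, then $(Ax)^2=x^2$ gives $c=0$.

(b) Replace $A$ by a power that fixes each null class and acts trivially on $\delta^\perp/\mathbb Z\delta$. Then $A\beta=\beta+\ell(\beta)\delta$ on $\delta^\perp$, and $\ell\ne0$ by (a). If $A^jx=x$, then
$$x\cdot\beta=x\cdot A^j\beta=x\cdot\beta+j\,\ell(\beta)\,x\cdot\delta,$$
so $x\cdot\delta=0$. Finally $\ell$ vanishes on $R$, and $\delta^\perp_{\mathbb Q}=R+R^\perp$ by definiteness. Hence $\ell\neq0$ on $R^\perp$. ∎

Consequently, **the $\Phi$-periodic curves of a discrete Painlevé equation are exactly the null curves.**

Over $\mathbb C$, put $\operatorname{per}(\gamma)=\int\omega\wedge\gamma$ for $\gamma\in H^2_c(X^\circ,\mathbb Q)$. The image of $H^2_c(X^\circ,\mathbb Q)\to H^2(X,\mathbb Q)$ is $R^\perp$, which contains $\delta$.

**Lemma 3.** *If $\gamma$ maps to a nonzero multiple of $\delta$, then $\operatorname{per}(\gamma)\ne0$. Hence $\omega$ is not exact on $X^\circ$, even as a smooth form. Also $X^\circ$ has no nonzero regular algebraic 1-form.*

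*Proof.* We may assume that $\gamma$ is integral and maps to $n\delta$ with $n>0$. Let $\iota:X\setminus D\to X$ be the inclusion and $\mathcal K=\ker(\mathcal O_X^*\to\mathcal O_D^*)$. Whether or not $D$ is reduced, the exponential gives an exact sequence of analytic sheaves
$$0\to \iota_!\mathbb Z\to\mathcal O_X(-D)\to\mathcal K\to1 .$$
Multiplication by $\omega$ identifies $\mathcal O_X(-D)$ with $\Omega^2_X$. The induced map
$$H_c^2(X\setminus D,\mathbb Z)\to H^2(X,\Omega_X^2)\cong\mathbb C$$
sends a compactly supported closed form $\gamma$ to $\int\omega\wedge\gamma^{0,2}=\operatorname{per}(\gamma)$.

If this vanishes, then $\gamma$ comes from $H^1(X,\mathcal K)$. So there is a line bundle with first Chern class $n\delta$ that is trivial on $D$. This means $\mathcal O_D(nD)\cong\mathcal O_D$. Riemann–Roch gives $h^1((n-1)\delta)=0$. Therefore $h^0(n\delta)=1+h^0(\mathcal O_D)\ge2$, a contradiction.

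Now let $\eta$ be a regular 1-form on $X^\circ$. By Lemma 1, $d\eta=c\omega$ with $c$ constant, so $c=0$. The first algebraic de Rham cohomology of $X^\circ$ vanishes by Lemma 1. So $\eta=dh$ with $h\in\mathcal O(X^\circ)$, and $\eta=0$. ∎

**Lemma 4.** *Let $A$ be as in Lemma 2. Suppose an automorphism $\mu$ of $H^2_c(X^\circ,\mathbb Q)$ is compatible with $A$ and satisfies $\operatorname{per}\circ\mu=\lambda\operatorname{per}$ for some $\lambda\in\mathbb C$. Then $A$ has finite order.*

*Proof.* Let $\Lambda\subset\mathbb C$ be the set of periods of classes that map to $0$ in $H^2(X)$. It is a finite-dimensional $\mathbb Q$-space, and $\lambda\Lambda\subset\Lambda$. Let $\tilde\delta$ lift $\delta$. Then $(\lambda-1)\operatorname{per}\tilde\delta\in\Lambda$, while $\operatorname{per}\tilde\delta\notin\Lambda$ by Lemma 3. If $\lambda\ne1$, multiplication by $\lambda-1$ is bijective on $\Lambda$, which is a contradiction. So $\lambda=1$.

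If $A$ had infinite order, lift the class $\beta$ of Lemma 2(b) to $\tilde\beta$. Then $\mu^j\tilde\beta-\tilde\beta$ maps to $n\delta$ and has period zero, contradicting Lemma 3. ∎

**Lemma 5.** (a) *A Sakai surface has finitely many $k$-automorphisms.*

(b) *Let $(X,\Phi)$ be an equation over the standard base, and $L\supset k$ a differential field. Then $\partial$ does not extend to a derivation of the structure sheaf of $X_L^\circ$.*

*Proof.* (a) An automorphism multiplies $\omega$ by a constant. By Lemma 4 the image of $\operatorname{Aut}X$ in $GL_{10}(\mathbb Z)$ is torsion, hence finite. The kernel fixes an ample class, so it is an algebraic group. Its Lie algebra embeds in $H^0(X^\circ,T_X)\cong H^0(X^\circ,\Omega^1)=0$.

(b) The obstruction to extending $\partial$ is a class in $H^1(X^\circ,T_X)$, compatible with field extension. So we may take $L=k$. Suppose an extension $v$ exists. By Lemma 1 the Lie derivative of the relative form $\omega$ along $v$ is $c\omega$, with $c\in k$.

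Spread out $X$, its null curves, a basis of $\operatorname{Pic}X$, $\omega$ and $v$ over a smooth connected complex curve $B$. Shrink $B$ so that the family of pairs $(X_b,X_b^\circ)$ is topologically locally trivial and $\partial$ has no zeros or poles. Transporting compact cycles by the local flow of $v$ shows that every period $p$ satisfies $\partial p=cp$. So parallel transport preserves $\operatorname{per}$ up to a scalar.

The isomorphism $\varphi:X\to X^\sigma$ is defined over a finite extension $\mathbb C(B')$ of the compositum of $\mathbb C(B)$ and $\sigma(\mathbb C(B))$. Specializing at a very general point of $B'$ gives an isomorphism $X_b\to X_{b'}$ between two very general fibres. Each is abstractly isomorphic to $X$, so it is a Sakai surface with no extra null curves.

Compose this isomorphism with parallel transport from $b'$ to $b$. We obtain $\mu$ as in Lemma 4, where $A$ is the action of $\Phi$ or of its inverse. This action has infinite order, a contradiction. ∎

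## 3. Finite covers

**Proposition 6.** *Let $(X,\Phi)$ be a discrete Painlevé equation and $F'/k(X)$ a finite extension of $\sigma$-fields. Then $F'=k(Y)$ for a Sakai surface $Y$ on which $\sigma$ defines a discrete Painlevé equation. The normalization $X'$ of $X^\circ$ in $F'$ is étale over $X^\circ$, and is the complement of finitely many points in $Y^\circ$.*

*Proof.* Let $\pi:Y_1\to X$ be the minimal resolution of the normalization of $X$ in $F'$. Then $\Phi$ lifts to $Y_1$. The branch curves are periodic, hence null. By purity, $X'=\pi^{-1}(X^\circ)$ is finite étale over $X^\circ$.

Put $P=\pi^*D$. It is nonzero, effective and nef, with $P^2=K_{Y_1}\cdot P=0$. Call a curve null if it is orthogonal to $P$. The null curves are the finitely many components of $Y_1\setminus X'$.

Two distinct null $(-1)$-curves $E,E'$ are disjoint. Otherwise $(E+E')^2\geq0$, so $E+E'$ is proportional to $P$ by the Hodge index theorem, whereas $K\cdot(E+E')=-2$. We can therefore contract all of them equivariantly, and repeat.

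We reach a surface $Y$ with no null $(-1)$-curve. The divisor $P$ is the pullback of a divisor on $Y$ with the same properties, which we again call $P$. By adjunction and the index theorem,
$$K_Y\cdot C\ge0\quad\text{for every null curve }C.\tag{1}$$

*The surface $Y$ is rational.* Every component of an effective pluricanonical divisor is null. So $\kappa(Y)\geq1$ would give infinitely many null curves.

If $\kappa(Y)=0$, then $K_Y$ is nef by (1), so $Y$ has a finite étale cover that is a K3 or abelian surface. The pullback of $P$ moves there, by Riemann–Roch or by translation. Again there would be infinitely many null curves.

If $Y$ is irrational and ruled, the class $F$ of a fibre of the Albanese fibration of $Y_1$ is $\Phi$-invariant. Lemma 2 gives $F\cdot P=\pi_*F\cdot\delta=0$, so all fibres are null. This too is impossible, and $Y$ is rational.

*The surface $Y$ is a Sakai surface.* We have $\chi(K_Y+P)=1$ and $h^2(K_Y+P)=0$. So $K_Y+P$ is effective, and its components are null. By (1),
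$$K_Y^2=K_Y\cdot(K_Y+P)\ge0.$$
The index theorem makes $K_Y$ a rational multiple of $P$, and the multiple is negative because $Y$ is rational. Thus $-K_Y$ is nef with square zero. There are finitely many null curves, so $h^0(-mK_Y)=1$.

The lift of $\Phi$ has infinite order on $\operatorname{Pic}Y_1\supset\pi^*\operatorname{Pic}X$, and it permutes the contracted curves. So it has infinite order on $\operatorname{Pic}Y$. The last assertion follows from the construction. ∎

The construction is canonical, so the $k(X)$-automorphisms of $F'$ act biregularly on $Y$.

**Proposition 7.** *The group $\pi_1^{\text{ét}}(X^\circ)$ is finite.*

*Proof.* Let $X'\to X^\circ$ be a connected étale Galois cover with group $G$. It suffices to bound $|G|$. There are finitely many covers of each degree, so a power of $\Phi$ lifts to $X'$. Let $Y_1$ and $Y$ be as in Proposition 6, and work over $\mathbb C$.

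Let $Z_1,Z_2,\dots$ be the connected components of the union of the nodal curves of $X$. Since $Z_i$ is of ADE type, a small punctured neighbourhood of it has a finite fundamental group $\Pi_i$. Let $G_i$ be the image of $\Pi_i$ in $G$. Then $\pi^{-1}(Z_i)$ has $|G|/|G_i|$ connected components. Their images in $Y$ are disjoint, and each is a point or a tree of nodal curves. The preimage of $D_Y$ in $Y_1$ is $\pi^{-1}(D)$.

Let $s$ be the number of nodal curves of $Y$. Computing the Euler characteristic of $Y\setminus D_Y$ gives
$$12-e(D_Y)-s=|G|\Big(e(X^\circ)+\sum_i\frac1{|G_i|}\Big).$$
If $D_Y$ has $r$ components, the left side is $11+b_1(D_Y)-(r+s)$. Lemma 1 gives $1\le r+s\le9$, and $b_1(D_Y)\le2h^1(\mathcal O_{D_Y})=2$. So the left side lies between $2$ and $12$.

The bracket is therefore a positive integer multiple of $1/\prod|\Pi_i|$. Hence $|G|\le12\prod|\Pi_i|$. ∎

By uniqueness of the universal cover, $\Phi$ lifts to it. Let $\widetilde X$ be the surface that Proposition 6 attaches to this cover. By purity, $\widetilde X^\circ$ has trivial étale fundamental group. The construction commutes with algebraically closed extension of $k$.

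**Lemma 8.** *A birational map between discrete Painlevé equations that commutes with $\Phi$ is an isomorphism.*

*Proof.* Let $W$ be the minimal resolution of the normalized graph, with projections $\rho_i:W\to Y_i$. Then $\Phi$ acts on $W$. For either $i$, the periodic curves on $W$ are the $\rho_i$-exceptional curves and the strict transforms of the null curves of $Y_i$. They are linearly independent and orthogonal to $\rho_i^*\delta_i$.

The divisor $\rho_2^*D_2$ is supported on these curves, so $\rho_1^*\delta_1\cdot\rho_2^*\delta_2=0$. Both classes are nef and primitive, so they are equal. Hence the divisors $K_W-\rho_i^*K_{Y_i}$ are linearly equivalent, and by independence they are equal. Their supports are the exceptional loci. So $\rho_1$ and $\rho_2$ contract the same curves. ∎

## 4. No invariant webs or connections

A *$\sigma$-module* over a $\sigma$-field $F$ is a finite-dimensional vector space with a semilinear bijection. Call a rank-two $\sigma$-module $V$ *large* if no $\operatorname{Sym}^dV$ with $d\ge1$ has a submodule of rank one. Equivalently, the projective line $\mathbb P(V)$ has no periodic closed point.

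It follows that largeness is unchanged by replacing $\sigma$ with a power, by a finite extension of $F$, and by twisting with a rank-one module. It also descends from any extension of $F$ to $F$.

If $V$ is large, then **every $\operatorname{Sym}^dV$ is simple**. Indeed, the Wronskian of a submodule of rank $r$, with $0<r\le d$, is a nonzero binary form of degree $r(d+1-r)$. It spans a submodule of rank one.

For a discrete Painlevé equation put $V=\Omega^1_{k(X)/k}$.

**Proposition 9.** *The module $V$ is large.*

*Proof.* A periodic closed point gives a line in $V\otimes F'$, stable under a power of $\sigma$, where $F'$ is its residue field. By §3 we may assume that $F'=k(X)$, that the line is $\sigma$-stable, and that $\pi_1^{\text{ét}}(X^\circ)=1$.

The line defines an invariant saturated subsheaf $\mathcal O(-N)\subset\Omega^1_X$, that is, a foliation. Lemma 2 gives $N\cdot\delta=0$. We claim that $N\in R$.

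Otherwise there is an integral class $\beta\in R^\perp$ with $N\cdot\beta<0$. Take a $(-1)$-curve $E$ and put
$$E_n=E+n\beta-\big(nE\cdot\beta+\tfrac12n^2\beta^2\big)\delta .$$
This class is integral because $\beta^2$ is even. It satisfies $E_n^2=-1$ and $E_n\cdot\delta=1$, so it is effective by Riemann–Roch.

Write $E_n\sim C+Z$, where $C$ is irreducible with $C\cdot\delta=1$ and $Z\geq0$ is supported on null curves. Since $E_n\cdot Z=E\cdot Z\ge0$ and $Z^2\le0$, adjunction gives
$$-1\le C^2=-1-2E\cdot Z+Z^2\le-1 .$$
So $Z^2=E\cdot Z=0$. Then $Z$ is a multiple of $\delta$ orthogonal to $E$, and $Z=0$. Thus $E_n$ is the class of a $(-1)$-curve.

As $n\to\infty$ we have $N\cdot E_n\to-\infty$. So for large $n$ the map $\mathcal O(-N)|_{E_n}\to\Omega^1_{E_n}$ vanishes for degree reasons, and $E_n$ is invariant by the foliation.

Jouanolou's theorem [Jo] states that a foliation of a projective surface with infinitely many invariant algebraic curves has a rational first integral. All but finitely many invariant curves then move in a pencil, and have nonnegative self-intersection. This contradicts $E_n^2=-1$ and proves the claim.

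Hence $\mathcal O(N)|_{X^\circ}$ is torsion. It is trivial, since $X^\circ$ has no nontrivial étale cover. This gives a nonzero regular 1-form on $X^\circ$, contradicting Lemma 3. ∎

**Proposition 10.** *No connection $\nabla:V\to V\otimes V$ commutes with $\sigma$.*

*Proof.* Pass to $\widetilde X$, so that $\pi_1^{\text{ét}}(X^\circ)=1$. The polar curves of $\nabla$ are periodic, so $\nabla$ is regular on $X^\circ$.

We have $\sigma\omega\in k^*\omega$. The torsion of $\nabla$ and the 1-form $\nabla\omega/\omega$ are therefore invariant elements of twists of $V$. They vanish by Proposition 9. The curvature is then trace-free, so it is an invariant element of a twist of $\operatorname{Sym}^2V$. It vanishes too.

Now work over $\mathbb C$. The monodromy group of $\nabla$ is finitely generated and linear, hence residually finite by Malcev's theorem. It has no nontrivial finite quotient, so it is trivial.

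Thus there are horizontal holomorphic 1-forms $\theta_1,\theta_2$ on $X^\circ$ with $\theta_1\wedge\theta_2=\omega$. They are closed because the torsion vanishes, and exact by Lemma 1. So $\omega$ is exact, contradicting Lemma 3. ∎

## 5. Proof of Theorem A

We may take $L$ algebraically closed. The Zariski closure of $y$ in $X_L$ is irreducible and $\Phi$-invariant. If it were a curve, that curve would be null, contrary to $y\in X^\circ$. This proves the dichotomy. The argument works over any algebraically closed base and in any ambient $\sigma$-field.

**Lemma 11.** *Let a solution $y$ be generic over a $\sigma$-field $L$. Then $y$ remains generic over any $\sigma$-extension of $L$ of transcendence degree at most one. It also remains generic over $L(z)$, for $z$ as in step 3 of Theorem C.*

*Proof.* In the first case the transcendence degree of $y$ drops by at most one, so the dichotomy applies.

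In the second case, adjoin to the ambient field a generic point $h$ of $G$, and set $\sigma h=ah$. Then $y$ is generic over $L(h)$. The point $h^{-1}\cdot z$ is fixed by $\sigma$, so $L(h,z)$ is generated over $L(h)$ by finitely many fixed elements. Adjoin them one at a time and use the first case. ∎

For the countability assertion, choose a countable field $C_0\subset\mathbb C$ such that $T$, $\sigma$ are defined over $C_0$, and $(X,\Phi)$ over $k_0=\overline{C_0(T)}$. The field $k$ is algebraic over an extension of $k_0$ generated by fixed elements. By Lemma 11, a solution in $X^\circ(k)$ cannot be generic over $k_0$. So it lies in the countable set $X(k_0)$. ∎

## 6. Proof of Theorems B and C

**Lemma 12.** *Let $\sigma$ act on $F[u_1,u_2]$ by $\sigma u=Ju+b$, with $J\in GL_2(F)$ and $b\in F^2$. Let $V$ be the $\sigma$-module with basis $\xi=(\xi_1,\xi_2)$ and $\sigma\xi=J\xi$. Suppose that $V$ is large and that no $F$-point of this affine plane is fixed by $\sigma$. Then:*

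(a) *the plane has no nonempty proper invariant closed subset;*

(b) *$V\otimes F(u)$ is large.*

*Proof.* (a) The top-degree form of the equation of an invariant curve would span a rank-one submodule of some $\operatorname{Sym}^dV$. The barycentre of a finite invariant set would be a fixed $F$-point.

(b) A rank-one submodule of $\operatorname{Sym}^dV\otimes F(u)$ is spanned by a form $Q(u,\xi)$ of degree $d$ in $\xi$, with coprime coefficients in $F[u]$. Then $\sigma Q\in F^*Q$. Let $Q_e$ be its top homogeneous part in $u$, of degree $e$. It spans a submodule of
$$\operatorname{Sym}^eV\otimes\operatorname{Sym}^dV=\bigoplus_{i=0}^{\min(e,d)}\operatorname{Sym}^{e+d-2i}V\otimes(\det V)^i .$$
The summands are simple. So $e=d$ and, after scaling, $Q_d=[u,\xi]^d$, where $[u,\xi]=u_1\xi_2-u_2\xi_1$.

The next part $Q_{d-1}$ lies in $\operatorname{Sym}^{d-1}V\otimes\operatorname{Sym}^dV$. The unique rank-two summand of this space consists of the forms $[w,\xi][u,\xi]^{d-1}$ with $w\in F^2$. Moving the origin to $w$ adds $d\,[w,\xi][u,\xi]^{d-1}$ to $Q_{d-1}$.

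So there is exactly one origin for which $Q_{d-1}$ has no component in that summand. This point depends only on the line $FQ$, so it is fixed by $\sigma$. This is a contradiction. ∎

**Proof of Theorem B.** Take $L$ algebraically closed and write $L(X)=L(x)$, with $x=(x_1,x_2)$. Introduce indeterminates $x',x'',\dots$ and put
$$F_j=L(x,x',\dots,x^{(j)}).$$
Their union is a $(\sigma,\partial)$-field, with $\partial x^{(j)}=x^{(j+1)}$ and $\sigma x^{(j)}=\partial^j(\varphi(x))$.

Write $\mathrm d_i$ for the Jacobian with respect to $x^{(i)}$. Put $J=\mathrm d_0\varphi\in GL_2(F_0)$, and let $\Theta$ be the dual of $V=\Omega^1_{F_0/L}$. The chain rule gives
$$\sigma x^{(j)}\in Jx^{(j)}+F_{j-1}^2\quad(j\geq1),\qquad \mathrm d_{j-1}(\sigma x^{(j)})=j\,\partial J\quad(j\ge2),\tag{2}$$
and $\mathrm d_i(\sigma h)=\sigma(\mathrm d_ih)J$ for $h\in F_i$. Let $\mathbb A_j$ be the affine plane over $F_{j-1}$ with coordinates $x^{(j)}$.

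*Claim. For all $j\geq1$, the module $V\otimes F_{j-1}$ is large and $\mathbb A_j$ has no fixed $F_{j-1}$-point.*

We use induction on $j$. Largeness follows from Proposition 9 when $j=1$, and from Lemma 12(b) and the previous step when $j>1$. Suppose that $r\in F_{j-1}^2$ is a fixed point, so that
$$\sigma(x^{(j)}-r)=J(x^{(j)}-r).\tag{3}$$

If $j=1$, setting $\partial x=r$ extends $\partial$ to a derivation of $L(X)$ that commutes with $\sigma$. Its polar curves are periodic, so it is regular on $X_L^\circ$. This contradicts Lemma 5(b).

Let $j\ge2$. Apply $\mathrm d_{j-1}$ to (3) and put $C=j^{-1}\mathrm d_{j-1}r$. By (2),
$$\sigma(C)J-JC=\partial J.\tag{4}$$
The right side has entries in $F_1$.

Suppose that $C$ has entries in $F_i$, with $2\le i\le j-1$. Applying $\mathrm d_i$ to (4) shows that $\mathrm d_iC$ is a morphism of $\sigma$-modules $\Theta\to\operatorname{End}\Theta$ over $F_i$. The source is simple of rank 2, and the target is a sum of simple modules of ranks 1 and 3. So $\mathrm d_iC=0$. Repeating this, we find that $C$ has entries in $F_1$.

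Put $\Gamma=\mathrm d_1C$. Applying $\mathrm d_1$ to (4) gives, for vectors $u$ and $w$,
$$(\sigma\Gamma)(Ju)\,Jw-J\,\Gamma(u)w=(\mathrm d_0^2\varphi)(u,w).$$
This is the equation for invariance of the connection $d-\Gamma$ on $\Theta$, except that $\Gamma$ has coefficients in $F_1$. We show that they lie in $F_0$.

Write $\omega=h\,dx_1\wedge dx_2$. By the usual transformation rules, the torsion $\Gamma(u)w-\Gamma(w)u$ and the form $d\log h+\operatorname{tr}\Gamma$ are invariant elements of twists of $V\otimes F_1$. Both therefore vanish.

Hence $\mathrm d_1\Gamma$ takes values in the symmetric trace-free tensors. These form a twist of $\operatorname{Sym}^3V$, which is simple of rank 4 over $F_1$. Applying $\mathrm d_1$ to the last display shows that $\mathrm d_1\Gamma$ is a morphism from $\Theta$ to this module. So it is zero.

Thus $\Gamma$ defines an invariant connection over $F_0$, contradicting Proposition 10. The claim is proved.

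Now let $y$ be generic over $L$. Suppose inductively that $x\mapsto y$ identifies $F_{j-1}$ with $L(y,\dots,\partial^{j-1}y)$. The Zariski closure of $\partial^jy$ in $\mathbb A_j$ is invariant. By Lemma 12(a) it is the whole plane. This completes the induction. ∎

**Proof of Theorem C.** Suppose that $y$ is generic over $L=L_i$. We show that it is generic over $L_{i+1}$.

In step 1, all the shifts of $z$ are differentially algebraic over $L$, and hence so is $L_{i+1}$. By Theorem B, $y$ is not algebraic over $L_{i+1}$. By Theorem A it is generic.

In steps 2 and 3, the algebraic closure $L'$ of $L(z)$ is a $\sigma$-field, and $y$ is generic over it by Lemma 11. Let $w$ be a transcendence basis of $L'/L$. Then $\sigma w$ is another one. Differentiating the algebraic relations between them shows that, for $j\geq 1$, the tuple $\partial^jw$ satisfies an invertible affine difference system over $L'(\partial w,\dots,\partial^{j-1}w)$.

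By Lemma 11, $y$ remains generic when all these derivatives are adjoined. The field $L_{i+1}$ is the algebraic closure of the result. ∎

## 7. Proof of Theorem D

The assertions about $\widetilde X$ follow from §3 and Lemma 5(a). Take $L$ algebraically closed.

*Step 1: pairwise independence suffices.* Assume that $\operatorname{trdeg}_LL(y_i,y_j)=4$ for all $i\ne j$. We prove differential independence by induction on $n$, starting from Theorem B.

Put $M_0=L(y_1,\dots,y_{n-1})$. It is enough to show that $y_n$ is generic over $M_0$. Indeed, by (2) and Lemma 11 it then stays generic over the differential field generated by $M_0$, and Theorem B applies over that field.

Suppose not. By Theorem A, $M=M_0(y_n)$ is a finite $\sigma$-extension of $M_0$. Put $V_i=\Omega^1_{L(y_i)/L}\otimes M$. Then
$$V_n\subset\Omega^1_{M/L}=V_1\oplus\dots\oplus V_{n-1}.$$
Each $V_i$ with $i<n$ is large. To see this, apply Proposition 9 over the algebraic closure of $L(y_l:l<n,\ l\ne i)$, descend to $M_0$, and pass to the finite extension $M$. So each projection $V_n\to V_i$ is zero or an isomorphism.

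Suppose two projections are nonzero, say to $V_1$ and $V_2$. Then $V_1\cong V_2$. Adjoin indeterminates $u=(u_1,u_2)$ with $\sigma u=J_2u$, where $J_2$ is the Jacobian of the second equation at $y_2$. Then $V_2\otimes M(u)$ has a rank-one submodule, namely the annihilator of $u$.

On the other hand, $y_1$ is generic over the $\sigma$-field $L''=L(y_2,\dots,y_{n-1},u)$, and $M(u)$ is finite over $L''(y_1)$. So $V_1\otimes M(u)$ is large by Proposition 9. This is a contradiction.

Therefore $V_n=V_i$ for some $i<n$. In characteristic zero this means that $y_n$ is algebraic over $L(y_i)$, contrary to the assumption.

*Step 2: dependent pairs.* Suppose that $\operatorname{trdeg}_LL(y_1,y_2)<4$. By Theorem A, the fields $L(y_1)$ and $L(y_2)$ have the same algebraic closure in $\mathcal U$.

Choose lifts $\tilde y_i\in\widetilde X_i(\mathcal U)$. The field $L(\tilde y_i)$ is the largest extension of $L(y_i)$ in $\mathcal U$ that is finite étale over $X_{i,L}^\circ$, so it is $\sigma$-stable. By Proposition 6 it contains every finite $\sigma$-extension of $L(y_i)$ in $\mathcal U$. Applying this to the compositum gives $L(\tilde y_1)=L(\tilde y_2)$.

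By Lemma 8, the resulting birational map $\widetilde X_{1,L}\dashrightarrow\widetilde X_{2,L}$ is an isomorphism, and it sends $\tilde y_1$ to $\tilde y_2$. The $k$-scheme $\operatorname{Isom}(\widetilde X_1,\widetilde X_2)$ is locally of finite type and has finitely many $L$-points, by Lemma 5(a). So the isomorphism is defined over $k$. ∎

In particular, at most $|\operatorname{Aut}\widetilde X|$ transcendents of any given equation are algebraic over $k(y)$, for a given transcendent $y$ of $X$.

## 8. Proof of Theorem E

Put $F=k(X)$. A fixed element of $F$ has periodic poles, so $F^\sigma=k^\sigma=\mathbb C$.

Let $\mathcal G_j=SL_2\ltimes\mathcal N_j$ be the group of $j$-jets of area-preserving germs of $(\mathbb C^2,0)$. The Lie algebra of $\mathcal N_j$ is $S^3\oplus\dots\oplus S^{j+1}$ with the truncated Poisson bracket, where $S^d$ denotes the binary forms of degree $d$. We have $\{S^3,S^d\}=S^{d+1}$, because the left side is a nonzero $SL_2$-submodule of the right. So the abelianization of $\mathcal N_j$ is $S^3$ for $j\geq2$.

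The frame bundle is a $\mathcal G_j$-torsor, which is trivial over $F$. On it $\Phi$ acts by an equation $\sigma h=a_jh$, with $a_j\in\mathcal G_j(F)$. Let $G_j\subset\mathcal G_j$ be the difference Galois group of this equation. We use three facts from Picard–Vessiot theory [PS, Ch. 1]:

* truncation maps $G_j$ onto $G_i$ for $i\le j$, up to conjugacy;
* in a representation of $\mathcal G_j$, stable subspaces and fixed vectors of $G_j$ correspond to submodules and invariant elements of the associated $\sigma$-module;
* if $G_j=\mathcal G_j$, then $F(\mathcal G_j)^\sigma=\mathbb C$.

A proper closed subgroup of $SL_2$ has a finite orbit on $\mathbb P^1$. So $G_1=SL_2$ by Proposition 9.

Next, $G_2\cap S^3$ is an $SL_2$-stable subspace, so it is $0$ or $S^3$. In the first case $G_2\cong SL_2$ is reductive, so it fixes a point of the affine space $\mathcal G_2/SL_2$. The associated bundle is that of torsion-free connections preserving $\omega$, and this contradicts Proposition 10. Hence $G_2=\mathcal G_2$.

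For $j\ge2$, the group $G_j\cap\mathcal N_j$ therefore surjects onto the abelianization of the unipotent group $\mathcal N_j$. So it equals $\mathcal N_j$, and $G_j=\mathcal G_j$. ∎

## 9. Proof of Corollary F

Here $X$ is the blow-up of $\mathbb P^1\times\mathbb P^1$ at two points on each side of the square $fg\in\{0,\infty\}$. The divisor $D=D_0+D_1+D_2+D_3$ is the strict transform of the square, numbered cyclically.

Restriction to $D$ gives the period map $\chi:D^\perp\to\operatorname{Pic}^0D=k^*$, where $D^\perp$ is the orthogonal of all the $D_i$ [Sa]. Up to inversion, its values on the six simple roots are
$$\frac{a_1}{a_2},\quad \frac{a_3}{a_4},\quad \frac{b_1}{b_2},\quad \frac{b_3}{b_4},\quad \frac{ta_1}{a_3},\quad \frac{qb_3}{tb_1}.$$
The square of the product of the last two is $q$ times a monomial in the first four. So the hypothesis makes $\chi$ injective. In particular there are no nodal curves.

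The surface $X^\circ$ contains the torus $\mathbb G_m^2$, and the exceptional curves kill the loops around the four sides. So $X^\circ$ is simply connected and $\widetilde X=X$.

Let $\tau\in\operatorname{Aut}X$. It acts on $\operatorname{Pic}^0D$ by the identity or by inversion, and it fixes the non-torsion element $\chi(\delta)$. So it acts by the identity. Since $\chi$ is injective, $\tau$ fixes $D^\perp$ pointwise.

Choose exceptional curves $E_i$ with $E_i\cdot D_j=\delta_{ij}$. Their existence shows that the $D_j$ span a primitive sublattice. The class $\tau E_i-E_i$ is orthogonal to $D^\perp$, so it is an integral combination of the $D_j$. Each $D_j$ has intersection number divisible by 4 with $D_1+2D_2+3D_3$. Therefore $\tau E_i$ meets the same component of $D$ as $E_i$, and $\tau$ fixes each $D_i$.

Thus $\tau$ is the identity on $\delta^\perp$, and on $\operatorname{Pic}X$ by Lemma 2(a). It descends to an automorphism of $\mathbb P^1\times\mathbb P^1$ that fixes the four sides and the eight points. So $\tau=1$.

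Finally, an algebraic function that is meromorphic on $\mathbb C^*$ is rational. The given solutions are therefore transcendents, and Theorem D applies. ∎

## References

[ADH] B. Adamczewski, T. Dreyfus, C. Hardouin, *Hypertranscendence and linear difference equations*, J. Amer. Math. Soc. 34 (2021).

[Bi] P. Biane, *Orthogonal polynomials on the unit circle, q-Gamma weights, and discrete Painlevé equations*, arXiv:0901.0947.

[BS] M. Bershtein, A. Shchechkin, *Folding transformations for q-Painlevé equations*, arXiv:2110.15320.

[CD] G. Casale, D. Davy, *Galois groupoid and confluence of difference equations*, arXiv:2006.02675.

[CL] S. Cantat, F. Loray, *Dynamics on character varieties and Malgrange irreducibility of Painlevé VI equation*, Ann. Inst. Fourier 59 (2009).

[Gi] M. Gizatullin, *Rational G-surfaces*, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

[HS] C. Hardouin, M. Singer, *Differential Galois theory of linear difference equations*, Math. Ann. 342 (2008).

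[Jo] J.-P. Jouanolou, *Hypersurfaces solutions d'une équation de Pfaff analytique*, Math. Ann. 232 (1978).

[JS] M. Jimbo, H. Sakai, *A q-analog of the sixth Painlevé equation*, Lett. Math. Phys. 38 (1996).

[Ma] T. Mase, *Studies on spaces of initial conditions for non-autonomous mappings of the plane*, J. Integrable Syst. 3 (2018).

[Ni] S. Nishioka, *On solutions of q-Painlevé equation of type $A_7^{(1)}$*, Funkcial. Ekvac. 52 (2009); *Decomposable extensions of difference fields*, ibid. 53 (2010); *Irreducibility of discrete Painlevé equation of type $D_7^{(1)}$*, ibid. 60 (2017); *Irreducibility of q-Painlevé equation of type $A_6^{(1)}$ in the sense of order*, J. Difference Equ. Appl. 18 (2012).

[NP] J. Nagloo, A. Pillay, *On the algebraic independence of generic Painlevé transcendents*, Compos. Math. 150 (2014).

[PS] M. van der Put, M. Singer, *Galois Theory of Difference Equations*, Lecture Notes in Math. 1666, Springer, 1997.

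[Sa] H. Sakai, *Rational surfaces associated with affine root systems and geometry of the Painlevé equations*, Comm. Math. Phys. 220 (2001).

[TOS] T. Tsuda, K. Okamoto, H. Sakai, *Folding transformations of the Painlevé equations*, Math. Ann. 331 (2005).
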